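\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\hs}{{\rm HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Universality and non universality of eigenvectors\\ for arbitrary deformations of Wigner-type matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be a real symmetric or complex Hermitian $N\times N$ matrix with independent centered entries of comparable variances and with $4+\gamma$ moments. We add to $W/\sqrt N$ an arbitrary deterministic matrix and study the joint local law of eigenvalues and eigenvectors at an arbitrary energy. If the mean level spacing is $o(N^{-1/2})$, this law depends on the entries only through their first two moments. In all other cases it is determined by three moments of every entry, four moments in a bounded number of rows, and the laws of the entries of a bounded block. Both statements are uniform in the dimension, the deformation and the energy. We also give a criterion for eigenvector projections to be independent Gaussian variables, independent of the eigenvalues. It applies in the bulk, at edges and at cusps.

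\medskip\noindent{\it Key words:} deformed Wigner matrices; eigenvectors; outliers; universality; Dyson equation.

\noindent Mathematics Subject Classification: 60B20, 15B52, 46L54.
\end{abstract}

\section{Introduction}
The following notation is used throughout.
\begin{itemize}
\item $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$. The upper half-plane is $\C^+$. Scalar products are linear in the second variable.
\item $\|\cdot\|$ and $\|\cdot\|_\hs$ are the operator and Hilbert--Schmidt norms, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable. For a nonzero matrix $\Theta\ge0$, we put $\Theta[B]=\Tr\Theta B$.
\item $(B_\alpha)$ is the orthonormal basis of self-adjoint matrices made of $e_ie_i^*$, $(e_ie_j^*+e_je_i^*)/\sqrt2$ and, if $\beta=2$, $\ii(e_ie_j^*-e_je_i^*)/\sqrt2$, with $i<j$. The indices of $\alpha$ are always called $i,j$, and $\partial_\alpha$ is the derivative along $B_\alpha$.
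\item $U$ is a G.O.E. or G.U.E. matrix with $\E|U_{12}|^2=1$. Its coordinates in this basis are independent $N(0,2/\beta)$.
\item $d_{LP}$ is the L\'evy--Prohorov distance between laws.
\end{itemize}
We do not divide by $\sqrt N$. Entries are of order one, and the semicircle lives on $[-2\sqrt N,2\sqrt N]$.

\subsection{Wigner matrices}
For a Wigner matrix, local spectral statistics forget the law of the entries. This was proved for eigenvalues at the edge in \cite{Sos} and in the bulk in \cite{ESY,TV}; see \cite{LSY} for the later history. Projections of eigenvectors on deterministic directions are asymptotically Gaussian \cite{KY1,BY}. Recent quantitative results are in \cite{BL,Osm}.

\subsection{Deformed Wigner matrices}
Adding a deterministic matrix $A$ can destroy universality. The basic example is the following.

\begin{proposition}[\cite{CDF}]\label{cdf}
Let $\beta=2$ and let the coordinates of $W$ be independent with a symmetric law $\mu$ of variance $1$ and fourth moment $m_4$, satisfying a Poincar\'e inequality. If $\theta>1$, the largest eigenvalue $\lambda$ of $W+\theta\sqrt N e_1e_1^*$ satisfies
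\[
\frac{\lambda-\sqrt N(\theta+\theta^{-1})}{1-\theta^{-2}}\ \xrightarrow{\rm law}\ \mu* N\Big(0,\frac{m_4-3}{2\theta^2}+\frac1{\theta^2-1}\Big).
\]
\end{proposition}

Here $\mu$ enters through $W_{11}$, and $m_4$ through the first row. Knowles and Yin \cite{KY2,KY3} treated the outliers of general finite rank deformations. They found that third moments shift an outlier even when the spike is flat. Capitaine and Donati-Martin \cite{CD} considered full rank block diagonal deformations. They showed that an isolated outlier, and the overlap of its eigenvector with the spike, fluctuate like a function of a finite block of $W$ plus a Gaussian variable.

In the other direction, eigenvalue statistics are universal in the bulk, at edges and at cusps for very general mean-field matrices \cite{AEK,AEKS,EKS,EHR}. These works assume that $A/\sqrt N$ and the normalized solution of the Dyson equation are bounded. The latter assumption fails near a critical or supercritical spike. Bulk eigenvectors of deformed models are Gaussian under regularity assumptions on $A$ \cite{Ben,MY}. In the critical window of the BBP transition \cite{BBP}, eigenvector laws have been found for Gaussian matrices \cite{BW,BWZ}. For a Wigner matrix plus an arbitrary $A$ of polynomial norm, Cipolloni, Erd\H os and Henheik \cite{CEH} recently proved local laws and bounds on eigenvectors.

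These results leave a general question. Given any $A$ and any energy, which features of the entries do the nearby eigenvalues and eigenvectors remember? We show that the three effects just described are the only ones.

\subsection{Main results}
Let $H=A+W$, where $A$ is any deterministic self-adjoint $N\times N$ matrix over $\F$. We fix $0<c_*\le1\le C_*$ and $0<\gamma\le1$, and make a single assumption.

\medskip\noindent{\bf (W)} {\it $W=\sum_\alpha\xi_\alpha B_\alpha$ with independent centered $\xi_\alpha$ such that $\E\xi_\alpha^2\ge c_*$ and $\E|\xi_\alpha|^{4+\gamma}\le C_*$.}

\medskip
Put $s_{ij}=\E|W_{ij}|^2$ for $i\ne j$, and choose any $s_{ii}\in[c_*/2,C_*]$. For $z\in\C^+$, let $M=M(z)$ be the unique solution with $\im M>0$ of the Dyson equation
\begin{equation}\label{mde}
M^{-1}=A-z-\cS[M],\qquad \cS[M]={\rm diag}\Big(\sum_js_{ij}M_{jj}\Big).
\end{equation}
For constant $s_{ij}$ this describes free convolution with a semicircle law. For $z=E+\ii\eta$, set
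\[
y=\eta+\im\Tr M,\qquad p(x)=y^{-1}\la x,\im M\,x\ra,\qquad p_i=p(e_i).
\]
Given $E\in\R$, the \emph{spacing} at $E$ is the unique $\eta\in(0,1]$ such that $\eta y=1$. The statements below refer to this value of $\eta$. It is of order $N^{-1/2}$ in the usual bulk, $N^{-1/4}$ at a cusp, $N^{-1/6}$ at a regular edge and $1$ at an isolated outlier.

The number $p(x)$ is the natural size of $|\la x,v\ra|^2$ for a unit eigenvector $v$ with eigenvalue near $E$. Accordingly, \emph{test vectors} are deterministic $x_1,\dots,x_r\in\F^N$ with $p(x_a)\le1$. Let $(\lambda_k,v_k)$ be the eigenvalues and orthonormal eigenvectors of $H$. The \emph{local measure} of $H$ is
\begin{equation}\label{meas}
\m(H)=\sum_k\delta_{(\lambda_k-E)/\eta}\,\big(1\oplus Z_kZ_k^*\big),\qquad Z_k=(\la x_a,v_k\ra)_{a\le r}.
\end{equation}
It records the eigenvalues and the compressions of the eigenprojections. We fix a metric for the vague topology on such matrix-valued measures. Finally, let
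\begin{equation}\label{weights}
w_i=p_i+y^{-2}\sum_{a\le r}\big(|(Mx_a)_i|^2+|(M^*x_a)_i|^2\big),\qquad S_\delta=\{i:w_i>\delta\}.
\end{equation}
We shall see that $\sum_iw_i\le C$. Hence $|S_\delta|\le C/\delta$ whatever $N$ is.

\begin{theorem}\label{T1}
For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,r,c_*,C_*,\gamma)>0$ such that the following holds for all $N$, $A$, $E$ and all test vectors. Let $W,W'$ satisfy {\bf (W)}, with $\E\xi_\alpha^2=\E\xi_\alpha'^2$ for all $\alpha$. Then
\[
d_{LP}\big(\m(A+W),\m(A+W')\big)\le\varepsilon
\]
in each of the following two cases.
\begin{itemize}
\item[(i)] $\eta\le\delta$.
\item[(ii)] $\xi_\alpha$ and $\xi'_\alpha$ have the same third moment for every $\alpha$, the same fourth moment if $i\in S_\delta$ or $j\in S_\delta$, and the same law if $i,j\in S_\delta$.
\end{itemize}
\end{theorem}

By Proposition \ref{cdf} and the shift found in \cite{KY2}, none of the three requirements in (ii) can be dropped, and (i) fails for $\eta$ of order one. Part (i) covers the critical BBP window, where it transfers the local statistics of the Gaussian models of \cite{BW,BWZ} to general entries. It equally covers spikes at a cusp, diverging numbers of spikes, and singularities of no standard shape. Part (ii) requires neither a spectral gap nor a block structure of $A$.

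The next results identify the eigenvector law. They concern sequences along which all the data may vary, except $r,c_*,C_*,\gamma$. Given a point process and an $r\times r$ matrix $\Gamma\ge0$, its \emph{$\Gamma$-marking} is the measure of the form \eqref{meas} in which the $Z_k$ are i.i.d., independent of the points, and centered Gaussian in $\F^r$ with covariance $\Gamma$ (circular if $\beta=2$).

\begin{theorem}\label{T2}
Assume {\bf (W)}, $\eta\to0$, and
\begin{equation}\label{const}
\frac{\la x_a,\im M(E+\eta\zeta)\,x_b\ra}{\im\Tr M(E+\eta\zeta)}\longrightarrow\Gamma_{ab}\qquad\text{for all }\zeta\in\C^+ .
\end{equation}
Then the distance $d_{LP}$ between $\m(H)$ and the $\Gamma$-marking of $\{(\lambda_k-E)/\eta\}$ tends to $0$.
\end{theorem}

\begin{theorem}\label{T3}
Assume {\bf (W)}, $\eta\to0$, $\eta\la x_a,\im M(z)x_b\ra\to\Gamma_{ab}$, and
\begin{equation}\label{flat}
\eta\im\Tr M(E+\eta\zeta)\longrightarrow1\qquad\text{for all }\zeta\in\C^+ .
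\end{equation}
Then $\m(H)$ converges in law to the $\Gamma$-marking of the ${\rm Sine}_\beta$ process of intensity $1/\pi$. Condition \eqref{flat} holds if $y^2\Tr(\im M)^2\to\infty$, and in particular if $\eta=o(N^{-1/4})$.
\end{theorem}

The exponent $1/4$ is optimal, as the cusp shows. The usual boundedness assumption reads $\|M\|=O(N^{-1/2})$ in our normalization. Much less suffices for Gaussian eigenvectors in all directions, cusps included.

\begin{corollary}\label{cor}
Assume {\bf (W)}, $\eta\to0$, $\eta\la x_a,\im M(z)x_b\ra\to\Gamma_{ab}$ and $\|M(z)\|=o(N^{-1/4})$. Then the conclusion of Theorem \ref{T2} holds.
\end{corollary}

Our results give the leading order law of each projection, without a rate. When an overlap concentrates, as that of an isolated outlier with its own spike does, they do not describe its second order fluctuation, which is the quantity computed in \cite{CD}.

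The large parameter in the proofs is $y$, which may grow arbitrarily slowly with $N$. So no factor $N^\varepsilon$ or $\log N$ may be lost. Section \ref{prelim} proves a local law without such losses for matrices with a Gaussian component, by halving that component repeatedly. This is a discrete relative of the method of characteristics \cite{vSW}; as in \cite{CEH}, errors are measured against $\im M$. Section \ref{comp} proves Theorem \ref{T1} by the comparison method of \cite{TV,EYY}. There a single smooth cut-off replaces the a priori local law for the interpolating matrices. Section \ref{gauss} proves the other results, using \cite{LSY} to identify the sine process. The Appendix collects consequences of the Poincar\'e inequality.

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Constants never depend on $N$, $A$, $z$, $\Theta$ or the choice of test vectors.

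\section{Preliminaries}\label{prelim}
\subsection{Elementary inequalities}
Let $G(z)=(H-z)^{-1}$, so that $G^*G=GG^*=\im G/\im z$. Let $d$ be the hyperbolic distance on $\C^+$. It satisfies $|u-v|\le(e^{d(u,v)}-1)\im v$. If $F$ is a holomorphic matrix function on $\C^+$ with $\im F>0$, the Schwarz--Pick lemma says that $\Theta[F]$ is $1$-Lipschitz for $d$. Hence
\begin{equation}\label{pick}
|\Theta[F(z')-F(z)]|\le(e^{d(z,z')}-1)\,\Theta[\im F(z)].
\end{equation}
By polarization, a bound of this type for all $\Theta=xx^*$ gives a bound for $\la x,\cdot\,x'\ra$, with the geometric mean of the two right-hand sides. We use this without further mention.

Two applications of Cauchy--Schwarz give the following \emph{summation rule}. Consider a product of arrays indexed by $i$, by $j$ or by $(i,j)$. If each of $i,j$ occurs in at least two factors, then the sum over $i,j$ of the modulus of the product is at most the product of the $\ell^2$ norms.

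The Poisson transform $\int\im(u-\zeta)^{-1}d\m(u)$ of the local measure consists of the numbers $\eta\im\Tr G(E+\eta\zeta)$ and $\eta\la x_a,\im G(E+\eta\zeta)x_b\ra$.

\begin{lemma}\label{poisson}
Let $\m_n,\m_n'$ be random positive matrix-valued measures whose Poisson transforms at $\ii$ are tight. Suppose that $\E\Phi(\m_n)-\E\Phi(\m'_n)\to0$ for every smooth compactly supported function $\Phi$ of finitely many values of the Poisson transform. Then $d_{LP}(\m_n,\m_n')\to0$.
\end{lemma}
\begin{proof}
Both sequences are tight. By uniqueness in the Herglotz representation, the functions $(1+u^2)\im(u-\zeta)^{-1}$ span a dense subspace of $C(\R\cup\{\infty\})$. So each $f\in C_c(\R)$ is within $\varepsilon/(1+u^2)$ of a finite combination of Poisson kernels. Therefore the limits in law of the two sequences agree along any subsequence.
\end{proof}

\subsection{The Dyson equation and free convolution}
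For any nonnegative profile $(s_{ij})$, equation \eqref{mde} has a unique solution with $\im M>0$, even if $z$ is replaced by a matrix with positive imaginary part \cite{HRS}. The solution is holomorphic in this matrix, being a locally bounded limit of fixed point iterates. For scalar $z$, $\Tr M$ is the Stieltjes transform of a measure of mass $N$.

We have $\im M=M^*DM=MDM^*$ with $D=\eta+\cS[\im M]$. Under {\bf (W)}, $D\asymp y$. Hence, for all $z\in\C^+$,
\begin{equation}\label{Mb}
\|Mx\|^2\asymp\|M^*x\|^2\asymp p(x),\qquad\|M\|\lesssim y^{-1},\qquad\sum_ip_i\le1 .
\end{equation}
In particular $\im\Tr M\lesssim\sqrt N$, so $\eta\mapsto\eta y$ increases from $0$ to $\infty$ and the spacing is well defined. If $\eta y\ge1$, then $y\ge1$, $\sum_iw_i\lesssim1$ and $w_i\lesssim y^{-2}$.

For a self-adjoint $K$ and $t>0$, put $R(\omega)=(K-\omega)^{-1}$ and $J(\omega)=\omega-t\Tr R(\omega)$. The solution of \eqref{mde} for $K+\sqrt tU$, that is, for $A=K$ and $s_{ij}=t$, is
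\[
M^K(z)=R(\omega_K),\qquad\omega_K=z+t\Tr M^K(z),\qquad J(\omega_K)=z .
\]
Here $\omega_K$ is the subordination function of \cite{Bia}. Since $\im J(\omega)=(1-t\|R(\omega)\|_\hs^2)\im\omega$, we have $\re J'(\omega_K)>0$. Thus $\im\omega_K(E+\ii\eta)$ increases with $\eta$.

\begin{lemma}\label{stab}
If $\omega,\omega',J(\omega')\in\C^+$ and $Y=\im\omega$, then
\[
|\omega'-\omega|\Big(\frac{\im J(\omega)}Y+\frac t4Y^2\Tr|R(\omega)|^4\Big)\le2|J(\omega')-J(\omega)| .
\]
\end{lemma}
\begin{proof}
With $R=R(\omega)$ and $R'=R(\omega')$, we have $J(\omega')-J(\omega)=(\omega'-\omega)(1-t\Tr RR')$ and
\[
2\re(1-t\Tr RR')=(1-t\|R\|_\hs^2)+(1-t\|R'\|^2_\hs)+t\|R^*-R'\|_\hs^2 .
\]
The first term is $\im J(\omega)/Y$ and the second is positive. For real $\lambda$, both $|\lambda-\omega|$ and $|\bar\omega-\omega'|$ are at least $Y$, so $|\lambda-\omega'|\le2|\lambda-\omega||\bar\omega-\omega'|/Y$. This gives $\|R^*-R'\|_\hs^2\ge Y^2\Tr|R|^4/4$.
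\end{proof}

\subsection{Replacement of the entries}
We use the Bernoulli interpolation of \cite{KY4}. Let $W,W'$ satisfy {\bf (W)} with the same variances. Let $H_\theta=A+W_\theta$, where the coordinates of $W_\theta$ are independent with laws $\theta\,{\rm law}(\xi_\alpha)+(1-\theta){\rm law}(\xi'_\alpha)$. Put $\Delta_k(\alpha)=\E\xi_\alpha^k-\E\xi_\alpha'^k$.

\begin{lemma}\label{lind}
Let $F$ be smooth and bounded, and $h_\alpha=\|\partial_\alpha^4F\|_\infty^{1-\gamma}\|\partial_\alpha^5F\|_\infty^\gamma$. Then
\[
|\E F(H_1)-\E F(H_0)|\lesssim\sup_\theta\E\Big[\Big|\sum_\alpha\Delta_3(\alpha)\partial_\alpha^3F(H_\theta)\Big|+\sum_\alpha|\Delta_4(\alpha)\partial_\alpha^4F(H_\theta)|\Big]+{\sum_\alpha}'h_\alpha ,
\]
where $\sum'$ runs over the $\alpha$ for which the two laws differ.
\end{lemma}
\begin{proof}
We have $\frac d{d\theta}\E F(H_\theta)=\sum'_\alpha\E[f_\alpha(\xi_\alpha)-f_\alpha(\xi_\alpha')]$, where $f_\alpha$ is $F(H_\theta)$ viewed as a function of the coordinate $\alpha$. Its fourth derivative is $\gamma$-H\"older with constant $2h_\alpha$. So each term equals $\E[\Delta_3f_\alpha^{(3)}(0)/6+\Delta_4f_\alpha^{(4)}(0)/24]+O(h_\alpha)$. Replacing the argument $0$ by the coordinate of $W_\theta$, which is centered, changes this by $O(h_\alpha)$.
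\end{proof}

For small $t>0$, let $\mathcal C_t$ be the class of matrices $A+X+\sqrt{2t}\,U$ whose coordinates have variances in $[c_*,C_*]$, where $X$ is independent of $U$ and has independent centered coordinates bounded by a constant $B_*$. This class is stable under the interpolation above.

\begin{lemma}\label{match}
For a suitable $B_*(c_*,C_*)$ and all small $t$, every $H$ satisfying {\bf (W)} has a companion $H^t\in\mathcal C_t$ with the same mean, whose centered coordinates have the same second and third moments, and the same fourth moments up to $O(t)$.
\end{lemma}
\begin{proof}
The moments of a centered law satisfy $m_4\ge m_2^2+m_3^2/m_2$. Conversely, given such numbers, let $u>0>v$ be defined by $u+v=m_3/m_2$ and $uv=-(m_4-m_3^2/m_2)/m_2$. Put the masses $m_2/(u(u-v))$ at $u$ and $m_2/(v(v-u))$ at $v$, and the remaining mass at $0$. This law is centered with moments $m_2,m_3,m_4$. Apply the construction to $(\E\xi_\alpha^2-4t/\beta,\ \E\xi_\alpha^3,\ \E\xi_\alpha^4+Ct)$.
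\end{proof}

\subsection{Dimension-free local laws}
\subsubsection{The scale $\eta\asymp y$}
In the next two statements $K=A+X$, where the coordinates $\xi_\alpha$ of $X$ are independent, centered, and satisfy a Poincar\'e inequality with constant $C_0$. Its profile is $s_{ij}=\E|X_{ij}|^2$ for $i\neq j$, with any $s_{ii}\in[0,C_0]$.

\begin{proposition}\label{global}
Let $M$ solve \eqref{mde} for $K$ at $\omega$. Put $R=R(\omega)$ and $Y=\im\omega$. If $\im\Tr M\le C_0Y$ and $Y\ge Y_0(q,C_0)$, then
\[
\|\Theta[R-M]\|_q\lesssim Y^{-1}\Theta[\im M],\qquad\|\Tr(R-M)\|_q\lesssim(\E\Tr|R|^4)^{1/2}.
\]
\end{proposition}
\begin{proof}
Put $P=\E R^*R=\im\E R/Y$, and assume for now that $\Tr P\le3C_0$. For deterministic $\Psi\ne0$, the functions $\log\|R\Psi\|_\hs$ and $\log\Tr|R|^4$ of $K$ are $O(1/Y)$-Lipschitz. By \eqref{reverse}, the $L^q$ norms of each of these variables are comparable to its mean. This applies in particular to $g_i=\|Re_i\|=\|R^*e_i\|$ and to $\nu_i=\|Ve_i\|$, where $V=R\Psi$. The gradient of $\Theta[R]$ is bounded by $\|R\Theta R\|_\hs$, so \eqref{Lq} gives
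\begin{equation}\label{fluct}
\|\Theta[R-\E R]\|_q\lesssim\min\big(\Theta[P],\ \|\Theta\|(\E\Tr|R|^4)^{1/2}\big).
\end{equation}

\emph{Step 1.} Let $\Delta=\E(X+\cS[\E R])R$. We claim that
\begin{equation}\label{key}
|\Tr\Psi\Delta|\lesssim(\E\|V\|_\hs^2)^{1/2}=\|P^{1/2}\Psi\|_\hs .
\end{equation}
Write $\Tr\Psi XR=\sum_\alpha\xi_\alpha f_\alpha$ with $f_\alpha=\Tr B_\alpha V$, so that $\partial_\alpha^kf_\alpha=(-1)^kk!\Tr B_\alpha(RB_\alpha)^kV$. We apply to each term the cumulant expansion \cite{KKP}
\[
\E\xi f(\xi)=\E\xi^2\,\E f'(\xi)+\tfrac12\E\xi^3\,\E f''(\xi)+O\Big(\E(1+|\xi|)^4\sup_{|u|\le|\xi|}|f'''(u)|\Big).
\]
The first order terms sum to $-\E\Tr\cS[R]V+O(\E\|R\|_\hs\|V\|_\hs)$. Adding $\E\Tr\cS[\E R]V$ leaves $-\sum_i{\rm Cov}(\cS[R]_{ii},V_{ii})$. Here ${\rm Var}\,\cS[R]_{ii}\lesssim1$ by \eqref{fluct}, and ${\rm Var}\,V_{ii}\lesssim\E g_i^2\nu_i^2\lesssim\E g_i^2\,\E\nu_i^2$. So this sum obeys \eqref{key}.

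By the summation rule, the second order terms sum to $O(\E\|R\|_\hs^2\|V\|_\hs)$.

Each monomial of $\partial_\alpha^3f_\alpha$ contains one entry of $V$, say in column $j$, and three entries of $R$. Using $|R_{ab}|\le\min(g_a,g_b)$, we bound it by $\nu_jg_jg_i^2$. Changing one coordinate by $u$ multiplies $g_i$ and $\nu_j$ by at most $1+|u|$. By H\"older's inequality and the comparability of moments, the remainders sum to $O((\Tr P)^{3/2}(\E\|V\|_\hs^2)^{1/2})$. This proves \eqref{key}.

\emph{Step 2.} By duality, \eqref{key} means that $\|\Delta P^{-1/2}\|_\hs\lesssim1$. Hence $\|\Delta\|\lesssim1/Y$. The matrix $M'=(A-\omega-\cS[\E R])^{-1}$ satisfies $M'(1-\Delta)=\E R$. Moreover $(\E R)(\E R)^*\le P$. Therefore
\[
M'-\E R=\E R\,(1-\Delta)^{-1}\Delta=P^{1/2}\,\Xi\, P^{1/2},\qquad\|\Xi\|_\hs\lesssim1 .
\]
Thus $|\Theta[M'-\E R]|\lesssim\Theta[P]$, and the trace norm of $M'-\E R$ is $O(\|P\|_\hs)$. So $\epsilon=\cS[\E R-M']$ has norm $O(\|P\|_\hs)=O(1/Y)$. By uniqueness, $M'=M(\omega+\epsilon)$. The Schwarz--Pick lemma for $u\mapsto\Theta[M(\omega+u\epsilon)]$ on the disc $|u|<Y/\|\epsilon\|$ gives
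\[
|\Theta[M'-M]|\lesssim Y^{-1}\|P\|_\hs\,\Theta[\im M].
\]
Since $\Theta[P]=\Theta[\im\E R]/Y$, it follows that $|\Theta[\E R-M]|\lesssim Y^{-1}\Theta[\im M]$. Also $|\Tr(\E R-M)|\lesssim\|P\|_\hs\le(\E\Tr|R|^4)^{1/2}$. With \eqref{fluct}, both claims follow.

These bounds improve $\Tr P\le3C_0$ to $\Tr P\le2C_0$. When $Y$ increases, $\im\Tr M/Y$ decreases, and $\Tr P\to0$ as $Y\to\infty$. So continuity in $Y$ removes the temporary assumption.
\end{proof}

\begin{lemma}\label{step}
Fix $t\in(0,1]$, $c>0$ and $q$. Let $M$ solve \eqref{mde} at $z$ for the profile $s_{ij}+t$, and let $y$ be defined from $M$. If $\eta y\ge c$ and $y\ge y_0(t,c,q,C_0)$, there is an event $\Omega$, determined by $K$, such that $\PP(\Omega^c)\le y^{-q}$ and, for all $\Theta$,
\[
\|1_\Omega\,\Theta[M^K(z)-M]\|_q\lesssim y^{-4/5}\,\Theta[\im M].
\]
On $\Omega$ we also have $\im\omega_K\asymp y$ and $y^2\Tr|M^K|^4\gtrsim\Tr(\im M)^2$.
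\end{lemma}
\begin{proof}
The matrix $M$ also solves the Dyson equation of $K$ at $\omega=z+t\Tr M$, and $Y=\im\omega\asymp y$. So Proposition \ref{global} applies. Put $\epsilon=\Tr(R(\omega)-M)$, $\Upsilon=\Tr|R(\omega)|^4$ and
\[
\Omega=\{\Upsilon\ge\tfrac12\E\Upsilon,\ |\epsilon|\le y^{1/5}\sqrt\Upsilon\}.
\]
The bound on $\PP(\Omega^c)$ follows from Proposition \ref{global} with a larger exponent, and from the concentration of $\log\Upsilon$.

We have $J(\omega)=z-t\epsilon$ and $\eta/Y+tY^2\Upsilon/4\ge\sqrt{t\eta Y\Upsilon}\gtrsim\sqrt\Upsilon$. On $\Omega$, $|\epsilon|/Y$ is much smaller than $\sqrt\Upsilon$. Lemma \ref{stab} then gives $|\omega_K-\omega|\lesssim y^{1/5}$, that is, $d(\omega_K,\omega)\lesssim y^{-4/5}$. The main bound follows from \eqref{pick} and Proposition \ref{global}. Finally $\Tr|M^K|^4\asymp\Upsilon$ on $\Omega$, and $Y^2\E\Upsilon\ge\Tr(\E\im R)^2\ge\frac14\Tr(\im M)^2$.
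\end{proof}

\subsubsection{Down to the spacing}
\begin{proposition}\label{local}
Let $H=K+\sqrt tU$ with $K$ deterministic and $t>0$. Put $M=M^K(z)$ and $\Lambda=\eta(\eta/t+\im\Tr M)$. For every $q$, with constants independent of $K$ and $t$:
\begin{itemize}
\item[(i)] $\PP\big(|\Theta[G(z)-M]|>C\Lambda^{-1/4}\Theta[\im M]\big)\le C_q\Lambda^{-q}$;
\item[(ii)] if $\Lambda\gtrsim1$ and $d(z,z')\lesssim1$, then $\|\Theta[G(z')-M]\|_q\lesssim\Theta[\im M]$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By scaling we take $t=1$, and we may assume that $\Lambda$ is large. Let $t_k=2^{-k}$, $K_0=K$ and $K_{k+1}=K_k+\sqrt{t_{k+1}}\,U_k$, with independent copies $U_k$ of $U$. We may take $H=\lim K_k$. Let $M_k$ be the solution at $z$ for $K_k+\sqrt{t_k}U$, given $K_k$. Since $|t_k\Tr M_k|\le t_kN/\eta$, we have $M_k\to G(z)$.

Condition on $K_k$, divide by $\sqrt{t_k}$, and apply Lemma \ref{step} with $t=1/2$. The parameter $y$ of that lemma is
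\[
y_k=\eta/\sqrt{t_k}+\sqrt{t_k}\im\Tr M_k .
\]
Its hypotheses hold as long as $\im\Tr M_k$ is within a factor $2$ of $\im\Tr M_0$. In that case, outside conditional probability $C_qy_k^{-2q}$,
\[
|\Theta'[M_{k+1}-M_k]|\le y_k^{-1/2}\,\Theta'[\im M_k]\qquad\text{for }\Theta'\in\{\Theta,I\},
\]
and $y_k\asymp\bar y_k:=2^{k/2}\eta+2^{-k/2}\im\Tr M_0$. There is $k_0\ge0$ such that $\bar y_k\gtrsim\sqrt\Lambda\,2^{|k-k_0|/2}$. So the relative errors sum to $O(\Lambda^{-1/4})$, which keeps the induction going, and the exceptional probabilities sum to $O(\Lambda^{-q})$.

(ii) Since $\Lambda=\eta\im\omega_K/t$, its value at $E+\ii L\eta$ is at least $L\Lambda$ for $L\ge1$. Apply (i) at that point, and the Schwarz--Pick lemma to $\Theta[G]$ and $\Theta[M^K]$. For large $L$ we get $d(\Theta[G(z')],\Theta[M])\le2\log L+O(1)$ outside probability $C_qL^{-q}$, for every $q$. Integrating this tail bound gives (ii).
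\end{proof}

A matrix $H\in\mathcal C_t$ can be written as $K+\sqrt tU$ with $K$ independent of $U$. By Lemma \ref{PI}, the coordinates of $K$ satisfy a Poincar\'e inequality with a constant depending on $t$. We apply Lemma \ref{step} and add to $\Omega$ the condition $\im\Tr M^K\ge\frac12\im\Tr M$. Proposition \ref{local}(ii), conditionally on $K$, then gives the following.

\begin{corollary}\label{class}
Let $H\in\mathcal C_t$, $\eta y\ge1$ and $y\ge y_0(t,q)$. There is an event $\Omega$ with $\PP(\Omega^c)\le y^{-q}$ such that, for $d(z,z')\lesssim1$ and all deterministic $x,x'\in\C^N$,
\begin{equation}\label{iso}
\|1_\Omega\la x,(G(z')-M(z))x'\ra\|_q\lesssim y\sqrt{p(x)p(x')} .
\end{equation}
The implicit constant does not depend on $t$.
\end{corollary}

\subsection{Relaxation of Dyson Brownian motion}
The next statement is Theorem 2.2 of \cite{LSY}; for $\beta=2$, see the remark that follows it there.

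\begin{proposition}[\cite{LSY}]\label{lsy}
Fix $\sigma>0$. Let $n^{\sigma-1}\le g\le n^{-\sigma}$, $g'\le n^{-\sigma}$ and $n^\sigma g\le\tau\le n^{-\sigma}g'^2$. Let $V$ be a deterministic real diagonal $n\times n$ matrix with $\|V\|\le n^C$ and
\[
n^{-1}\im\Tr(V-\zeta)^{-1}\asymp1\qquad\text{for }|\re\zeta|\le g',\quad g\le\im\zeta\le10 .
\]
Let $\rho$ be the density at $0$ of the free convolution of the spectral law of $V$ with the semicircle law of variance $\tau$. Then the correlation functions of the eigenvalues of $n\rho(V+\sqrt{\tau/n}\,U)$ converge vaguely, as $n\to\infty$, to those of the ${\rm Sine}_\beta$ process of intensity $1$.
\end{proposition}
This process is determined by its correlation functions, so convergence in law follows.

\section{Proof of Theorem \ref{T1}}\label{comp}
\subsection{A cut-off at the microscopic scale}\label{cut}
In Sections \ref{cut} and \ref{tight}, $z$ is any point with $\eta y\ge1$. Test vectors and weights refer to this point. Fix finitely many $\zeta\in\C^+$, including $\ii$. The letter $G$ stands for any of the resolvents $G(E+\eta\zeta)$, and $\sum_G$ runs over them. An \emph{observable} $\Phi(H)$ is a smooth function of the numbers $y^{-1}\im\Tr G$ and $y^{-1}\la x_a,\im G\,x_b\ra$, bounded together with its derivatives.

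Let $\mu,\nu$ run over the disjoint union of the indices $i\le N$ and $a\le r$. Set $w_a=1$ and
\[
f_i=w_i^{-1/4}e_i,\qquad f_a=y^{-1/2}x_a,\qquad\hat G_{\mu\nu}=\la f_\mu,Gf_\nu\ra,
\]
except that the constant $\la f_a,\re M(z)f_b\ra$ is subtracted from $\hat G_{ab}$. For even $m$, define
\[
Q_m=\sum_G\Big(y^{-1}\im\Tr G+\sum_\mu w_\mu|\hat G_{\mu\mu}|^m+\sum_{\mu,\nu}w_\mu w_\nu|\hat G_{\mu\nu}|^{2m}\Big).
\]
By \eqref{Mb} we have $|M_{ij}|\lesssim(p_ip_j)^{1/4}$ and $y\,p(f_\mu)\lesssim1$. By \eqref{weights}, $y^{-1/2}|(Mx_a)_i|\lesssim w_i^{1/4}$, and similarly for $M^*$. So in the setting of Corollary \ref{class},
\begin{equation}\label{Qb}
\|1_\Omega Q_m\|_q\lesssim1\qquad\text{uniformly in $t$, for }y\ge y_0(t,m,q).
\end{equation}
Take $m\ge80/\gamma$ and $L\ge1$. Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $F=\Phi\,\chi(Q_m/L)$ and
\[
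b_i=\sum_G\Big[(\im\hat G_{ii})^{1/2}+\Big(\sum_\mu w_\mu\big(|\hat G_{\mu i}|^{2m}+|\hat G_{i\mu}|^{2m}\big)\Big)^{1/2m}\Big].
\]

\begin{lemma}\label{der}
At every self-adjoint matrix, and for every set $S$,
\[
\sum_\alpha|\partial_\alpha^4F|\lesssim L,\qquad\sum_{\alpha:\,i,j\notin S}|\partial_\alpha^4F|\lesssim L\Big(\sum_{i\notin S}w_ib_i^2\Big)^{1/2},\qquad h_\alpha\lesssim L(w_iw_j)^{1+\gamma/8}.
\]
If $\eta y=1$, then also $\sum_\alpha|\partial_\alpha^3F|\lesssim(Ly)^C$.
\end{lemma}
\begin{proof}
Let $D_{ij}=1+b_i+b_j+\sum_G\sum_{k,l\in\{i,j\}}|\hat G_{kl}|$. On the support of $F$,
\begin{equation}\label{Dsum}
\sum_{i,j}w_iw_jD_{ij}^m\lesssim L .
\end{equation}
From $\partial_\alpha^kG=(-1)^kk!(GB_\alpha)^kG$ we get
\[
|\partial_\alpha^k\hat G_{\mu\nu}|\lesssim(w_iw_j)^{k/4}D_{ij}^{k-1}u_\mu u_\nu,\qquad u_\mu=\sum_{l\in\{i,j\}}(|\hat G_{\mu l}|+|\hat G_{l\mu}|).
\]
The norm of $u_\mu u_\nu$ in $L^{2m}(w\otimes w)$ and that of $u_\mu^2$ in $L^m(w)$ are $O((b_i+b_j)^2)$. For the trace, $\eta y\ge1$ gives $y^{-1}|(G^2)_{kl}|\lesssim(\im G_{kk}\im G_{ll})^{1/2}$. So $y^{-1}|\partial_\alpha^k\Tr G|\lesssim(w_iw_j)^{k/4}D_{ij}^{k-1}(b_i+b_j)^2$. The chain rule and H\"older's inequality now give, for $1\le k\le5$,
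\[
|\partial_\alpha^kF|\lesssim(w_iw_j)^{k/4}(b_i+b_j)D_{ij}^{2k-1}\,1_{Q_m\le2L}.
\]
The first two claims follow from \eqref{Dsum} and Cauchy--Schwarz. The third follows from $D_{ij}^m\lesssim L/(w_iw_j)$, because $(4+\gamma)(\frac14-\frac2m)\ge1+\frac\gamma8$.

For the last claim, expand $\partial_\alpha^3F$ and apply the summation rule in $i,j$, with all the indices $\mu,\nu$ fixed. The norms that occur satisfy
\[
\|G\|_\hs^2+y^{-2}\|G^2\|_\hs^2\lesssim Ly^2,\qquad\|Gf_\mu\|^2=\|G^*f_\mu\|^2\lesssim y\im\hat G_{\mu\mu}.
\]
H\"older's inequality then bounds the sums over $\mu,\nu$ by powers of $1+Q_m$.
\end{proof}

\subsection{Tightness and reduction to the class $\mathcal C_t$}\label{tight}
\begin{proposition}\label{reduce}
Assume {\bf (W)} and $\eta y\ge1$.
\begin{itemize}
\item[(i)] If $y\ge y_0(t)$, then $|\E\Phi(H)-\E\Phi(H^t)|\lesssim\sqrt t$.
\item[(ii)] For every $m$, the variables $Q_m$ are tight, uniformly in $N$, $H$, $z$ and the test vectors.
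\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $m\ge80/\gamma$. Lemmas \ref{lind}, \ref{match} and \ref{der} give
\[
|\E F(H)-\E F(H^t)|\lesssim L(t+y^{-\gamma/2}).
\]
By \eqref{Qb}, $\PP(Q_m(H^t)>L)\lesssim1/L+1/y$. Take $L=t^{-1/2}$. The choice $\Phi=1$ shows that $\PP(Q_m(H)>2L)\lesssim\sqrt t$ for $y\ge y_0(t)$. This yields (i), and also (ii) in the range $y\ge y_0$.

Suppose now that $y<y_0$, and let constants depend on $y_0$. Then $1/y_0\le\eta\le y_0$. So $z^\sharp=E+\ii y_0$ is at bounded hyperbolic distance from $z$, and the previous bound applies at $z^\sharp$. We mark the objects attached to $z^\sharp$ by $\sharp$. By \eqref{pick} we have $y^\sharp\asymp1$ and $p^\sharp(x)\asymp p(x)$, so the $x_a$ are test vectors at $z^\sharp$ up to a constant factor. Also $|((M^\sharp-M)x_a)_i|\lesssim\sqrt{p_i}$, and similarly for adjoints, so $w_i^\sharp\asymp w_i$. Applying \eqref{pick} to $G$ gives
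\[
|\hat G_{\mu\nu}|\lesssim1+|\hat G^\sharp_{\mu\nu}|+|\hat G^\sharp_{\mu\mu}\hat G^\sharp_{\nu\nu}|^{1/2},\qquad\im\Tr G\lesssim\im\Tr G^\sharp .
\]
Hence $Q_m\lesssim(1+Q_m^\sharp)^2$, which completes the proof of (ii).
\end{proof}

From now on $\eta y=1$. Arguing by contradiction, it is enough to prove Theorem \ref{T1} along sequences of data with $\delta\to0$, and we may pass to subsequences. By Lemma \ref{poisson} and Proposition \ref{reduce}(ii), we have to show that $\E\Phi(H)-\E\Phi(H')\to0$ for each observable, where $H'=A+W'$.

\subsection{Spacing of order one}
Suppose that $\eta$ is bounded below, so that we are in case (ii) of the theorem. Write $S=S_\delta$. In Lemma \ref{lind}, $\Delta_3$ vanishes, $\Delta_4$ is supported on $i,j\notin S$, and $\sum'h_\alpha\lesssim L\delta^{\gamma/8}$. Since $w_i\le\delta$ outside $S$,
\begin{gather*}
\sum_{i\notin S}w_i\im\hat G_{ii}\le\sqrt\delta\,\im\Tr G,\\
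\sum_{i\notin S}\sum_\mu w_iw_\mu\big(|\hat G_{\mu i}|^2+|\hat G_{i\mu}|^2\big)\le2\sqrt\delta\sum_\mu w_\mu\|Gf_\mu\|^2\lesssim\frac{\sqrt\delta}\eta\sum_\mu w_\mu\im\hat G_{\mu\mu}.
\end{gather*}
Fix $L'$. On $\{Q_{2m}\le L'\}$ both quantities tend to $0$, while the last double sum with exponent $4m$ in place of $2$ stays bounded. By interpolation, it tends to $0$ with exponent $2m$. Hence $\sum_{i\notin S}w_ib_i^2\to0$ uniformly on this event. Lemmas \ref{lind} and \ref{der} give
\[
\limsup|\E\Phi(H)-\E\Phi(H')|\lesssim\sup\PP(Q_m>L)+L\sup\PP(Q_{2m}>L'),
\]
with suprema over all data satisfying {\bf (W)}. Let $L'\to\infty$ and then $L\to\infty$, and use Proposition \ref{reduce}(ii).

\subsection{Vanishing spacing}
Suppose that $\eta\to0$; only the variances are now assumed to match. If $y^2\Tr(\im M)^2\to\infty$, Theorem \ref{T3} shows that $\m(H)$ and $\m(H')$ have the same limit along a subsequence. (The proof of that theorem does not use the present subsection.) It remains to treat the case
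\begin{equation}\label{crit}
\sum_ip_i^2\le y^{-2}\Tr(\im M)^2\lesssim y^{-4}.
\end{equation}
By Proposition \ref{reduce}(i) we may assume that $H,H'\in\mathcal C_t$ with $t$ fixed. Then \eqref{iso} holds for every $H_\theta$.

Apply Lemma \ref{lind} to $F$ with $L=y^{\gamma/8}$. Then $\sum h_\alpha\to0$. By \eqref{Qb}, the event $\Omega\cap\{Q_m<L\}$ has probability $1-O(y^{-q})$ for any chosen $q$. By Lemma \ref{der}, its complement contributes $o(1)$. On this event the derivatives of $F$ are those of $\Phi$. Below, $L^q$ norms are taken on $\Omega$.

The trace $y^{-1}\Tr G$ is a combination, with weights $p_k$ of total mass at most $1$, of the numbers $y^{-1}\la x,Gx\ra$ with $x=e_k/\sqrt{p_k}$. So by the chain rule it suffices to bound sums over $\alpha$ of products of derivatives of quantities $y^{-1}\la x,Gx'\ra$, uniformly in $p(x),p(x')\le1$. Here $G$ may also denote an adjoint, in which case $M$ is replaced by $M^*$.

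Expand such a product, of total order $k\in\{3,4\}$, into monomials. Each monomial contains $k$ occurrences of $i$ and $k$ of $j$. Its factors are \emph{inner entries} $G_{ii},G_{ij},G_{ji},G_{jj}$ and at least two \emph{ends}. An end has the form $y^{-1/2}\la x,Ge_i\ra$ or $y^{-1/2}\la e_i,Gx\ra$, or the same with $j$. By \eqref{iso}, an end at $i$ has $L^q$ norm $O(\ell_i)$, where
\[
\ell_i=\sqrt{yp_i}+y^{-1/2}\sum_x\big(|(Mx)_i|+|(M^*x)_i|\big)
\]
and the sum is over the finitely many vectors involved. By \eqref{Mb} and \eqref{crit},
\begin{equation}\label{ell}
\sum\ell_i^2\lesssim y,\qquad\sum\ell_i^4\lesssim y^{-2},\qquad\text{hence}\quad\sum\ell_i^3\lesssim y^{-1/2}.
\end{equation}
Inner entries satisfy $\|G_{ij}-M_{ij}\|_q\lesssim\ell_i\ell_j$ and $\|G_{ij}\|_q\lesssim(p_ip_j)^{1/4}$.

\emph{Order four.} An index carrying $a$ ends contributes $\sum_i\ell_i^ap_i^{(4-a)/4}\lesssim y^{-a/2}$. There are at least two ends, so the total is $O(y^{-1})$.

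\emph{Order three.} The monomials come with bounded deterministic coefficients $\kappa_{ij}$. Write each factor $G_{ii}$ as $M_{ii}+(G_{ii}-M_{ii})$, and similarly for $G_{jj}$. We distinguish terms by the number of factors $M_{ii},M_{jj}$ that they contain.

If there is none, the sum is bounded by terms of the form $\sum_{i,j}(|M_{ij}|+|M_{ji}|)^c(\ell_i\ell_j)^{3-c}$ with $c\in\{0,1,2\}$. These are $O(y^{-1})$, by \eqref{ell} and $\|M\|_\hs\lesssim1$.

If there is one, say $M_{jj}$, then $j$ occurs exactly once more. We sum over $j$ first. This replaces $e_j$ by a deterministic vector $h$ with $|h_j|=|\kappa_{ij}M_{jj}|$. Thus $\|h\|\lesssim1$ and $p(h)\lesssim y^{-2}$. By \eqref{iso}, an end at $h$ is $O(y^{-1/2})$ in $L^q$, and an entry of $G$ between $e_i$ and $h$ is $O(\sqrt{p_i})=O(y^{-1/2}\ell_i)$. In both cases the total is $O(y^{-1/2}\sum\ell_i^3)=O(y^{-1})$.

If there are two, the sum has the form $y^{-1}\la x,GBGx'\ra$, with $B$ deterministic and $\|B\|_\hs\lesssim1$. Split the singular value decomposition of $B$ at the level $y^{-1/2}$. The large singular values sum to $O(y^{1/2})$. Since ends at unit vectors are $O(y^{-1/2})$, they contribute $O(y^{-1/2})$. For the remaining part $B_0$, \eqref{iso} and \eqref{crit} give
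\[
\E1_\Omega\|B_0Gx'\|^2\lesssim\|B_0Mx'\|^2+y\Tr(B_0^*B_0\im M)\lesssim\|B_0\|^2+\|B_0\|\|B_0\|_\hs\lesssim y^{-1/2}.
\]
As $\E1_\Omega\|G^*x\|^2\lesssim y^2$, this part contributes $O(y^{-1/4})$ in $L^1$.

All terms tend to $0$, and Theorem \ref{T1} follows.\qed

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{gauss}
\subsection{Reduction to a Gaussian matrix with a source}\label{source}
We start with the last sentence of Theorem \ref{T3}. Fix $t$, write $H^t=K+\sqrt tU$, and let $z'=E+\eta\zeta$. By Lemmas \ref{stab} and \ref{step}, with probability tending to $1$,
\[
|\omega_K(z')-\omega_K(z)|\lesssim\frac{\eta}{\Tr(\im M)^2}.
\]
This is $o(y)$ if $y^2\Tr(\im M)^2\to\infty$. Then $\Tr M^K(z')-\Tr M^K(z)=o(y)$. Lemma \ref{step} at $z$ and $z'$ transfers this to $M$, which gives \eqref{flat}. Finally $y^2\Tr(\im M)^2\ge y^2(\im\Tr M)^2/N\sim y^4/N$.

For the remaining assertions we may pass to subsequences. By Montel's theorem we can assume that
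\[
\eta\big(\Tr M(E+\eta\zeta)-\re\Tr M(z)\big)\longrightarrow\varphi(\zeta),\qquad\varphi(\ii)=\ii .
\]
Condition \eqref{flat} means that $\varphi$ is constant. We can also assume that $\m(H)$ and all the $\m(H^{1/k})$, for large $k$, converge in law. By Proposition \ref{reduce} and Lemma \ref{poisson}, the limit for $H^{1/k}$ tends to the limit for $H$ as $k\to\infty$. Marking is continuous for convergence in law. So it suffices to treat $H=K+\sqrt tU\in\mathcal C_t$.

By Lemma \ref{step}, our hypotheses on $M$ hold for $M^K$ in probability. Along a subsequence they hold almost surely, first for countably many $\zeta$ and then for all $\zeta$ by \eqref{pick}. We condition on $K$, diagonalize it, and divide $H$ by $\eta$. We are left with the following setting, in which $M$ now denotes $M^K$:
\begin{equation}\label{setting}
\begin{gathered}
H=K+\sqrt tU,\quad K={\rm diag}(\kappa_k),\quad t\to\infty,\quad z=E+\ii,\\
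\Tr M(E+\zeta)-\re\Tr M(z)\to\varphi(\zeta),\qquad\la x_a,\im M(z)x_b\ra\to\Gamma_{ab}.
\end{gathered}
\end{equation}
Section \ref{constant} treats constant $\varphi$, which gives Theorem \ref{T3} and the corresponding case of Theorem \ref{T2}. Section \ref{nonconstant} treats nonconstant $\varphi$ under \eqref{const}.

\subsection{Random signs}
Consider a diagonal matrix plus a multiple of $U$, with $z=E+\ii$, $\im\Tr M\asymp1$ and $\la x_a,\im Mx_a\ra\lesssim1$. Put $\pi_k=\im M_{kk}$ and $c_k=(\la x_a,e_k\ra)_{a\le r}$. Then $Z_j=\sum_kc_kv_j(k)$ and $\sum_k|c_k|^2\pi_k\lesssim1$. For a fixed $b$, let $\mathcal J=\{j:|\lambda_j-E|\le b\}$. By Proposition \ref{local}(ii), for all $q$ and $x$,
\begin{equation}\label{window}
\big\||\mathcal J|\big\|_q\lesssim1,\qquad\Big\|\sum_{j\in\mathcal J}|\la x,v_j\ra|^2\Big\|_q\lesssim\la x,\im Mx\ra .
\end{equation}

\begin{lemma}\label{signs}
Let $\mathcal K$ be a deterministic set of indices with $\max_{k\in\mathcal K}|c_k|^2\pi_k\to0$. Suppose that, for every $b$,
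\begin{equation}\label{que}
\sum_{k\in\mathcal K}c_kc_k^*\,v_j(k)\overline{v_{j'}(k)}=\delta_{jj'}\Gamma'+o_\PP(1),\qquad j,j'\in\mathcal J .
\end{equation}
Then the limits in law of $\m(H)$ are unchanged if the partial sums $\sum_{k\in\mathcal K}c_kv_j(k)$ are replaced by i.i.d. Gaussian vectors of covariance $\Gamma'$, independent of $H$.
\end{lemma}
\begin{proof}
Conjugate $H$ by the diagonal matrix with independent uniform unimodular entries $\epsilon_k\in\F$ for $k\in\mathcal K$, and $1$ elsewhere. The law of $H$, its eigenvalues and the coordinates outside $\mathcal K$ are unchanged. The partial sums become $\sum_{k\in\mathcal K}\epsilon_kc_kv_j(k)$. Given $H$, these are sums of independent centered terms with covariance \eqref{que}. For $\beta=2$ their pseudo-covariance is zero. By \eqref{window}, the Lyapunov sum $\sum_{k\in\mathcal K}|c_k|^4(\sum_{j\in\mathcal J}|v_j(k)|^2)^2$ has mean $O(\sum_{k\in\mathcal K}|c_k|^4\pi_k^2)=o(1)$. The central limit theorem, applied conditionally on $H$, concludes the proof.
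\end{proof}

\subsection{The case of a locally constant density}\label{constant}
Assume \eqref{setting} with $\varphi\equiv\ii$.

\subsubsection{A regular source}
For fixed $T$, write $H=K'+\sqrt TU$ with $K'=K+\sqrt{t-T}\,U'$. Let $M_T$ be the Dyson solution for $K'$. By uniqueness, $M_T(w+T\Tr M(w))=M(w)$ for $w\in\C^+$. Translate $K$ and $E$ so that $\omega_T=z+T\Tr M(z)$ is purely imaginary. Then $\Tr M_T(\zeta)-\Tr M(z)\to0$ for $\im\zeta>T$. By Vitali's theorem this holds locally uniformly in $\C^+$. The subordination point of $M_T(\zeta)$ is therefore $\omega_K(z)+o(t)$. By \eqref{pick}, $\la x_a,(M_T(\zeta)-M(z))x_b\ra\to0$ as well.

Now let $T\to\infty$, and put $L=T^{10}$ and $\ell=T^{1/4}$. We let $T=o(t)$ grow so slowly that the convergences above are uniform on $\{|\zeta|\le4L,\ \im\zeta\ge1\}$. Apply Proposition \ref{local}(i) to $K'$ on a grid of mesh $1$, and then \eqref{pick}. With probability tending to $1$, $R(\zeta)=(K'-\zeta)^{-1}$ satisfies
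\begin{equation}\label{reg}
\Tr(R(\zeta)-M(z))=o(1),\qquad\la x_a,(R(\zeta)-M(z))x_b\ra=o(1),
\end{equation}
uniformly for $|\zeta|\le3L$ and $\im\zeta\ge T^{1/8}$. We condition on such a $K'$ and diagonalize it. In the rest of Section \ref{constant}, $\kappa_k$, $c_k$ and $\pi_k$ refer to the decomposition $H=K'+\sqrt TU$.

By Rouch\'e's theorem, the solution of $\omega_*=z+T\Tr R(\omega_*)$ is $\omega_*=\ii T+o(T)$. Thus $\pi_k\asymp T/(T^2+\kappa_k^2)$. Stieltjes inversion in \eqref{reg} gives, uniformly over intervals $I\subset[-2L,2L]$ of length between $\ell$ and $2\ell$,
\begin{equation}\label{blocks}
\#\{k:\kappa_k\in I\}=(1+o(1))\frac{|I|}\pi,\qquad\sum_{\kappa_k\in I}c_kc_k^*=(\Gamma+o(1))\frac{|I|}\pi .
\end{equation}
Evaluating \eqref{reg} at $\kappa_k+\ii T^{1/8}$ and at $\ii L$ gives
\begin{equation}\label{tails}
\max_{|\kappa_k|\le L}|c_k|^2\lesssim T^{1/8},\qquad\sum_{|\kappa_k|>L}\frac{1+|c_k|^2}{\kappa_k^2}\lesssim\frac1L .
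\end{equation}

\subsubsection{The eigenvalues}
Proposition \ref{lsy} cannot be applied in dimension $N$, because $T$ need not be a power of $N$. We first reduce the dimension. Let $K_1$ carry the $n\asymp L$ eigenvalues of $K'$ in $[-L,L]$, and let $K_2$ carry the others. Write
\[
H=\begin{pmatrix}H_1&\sqrt T\,V\\ \sqrt T\,V^*&H_2\end{pmatrix},
\]
and let $G_1,G_2$ be the resolvents of $H_1,H_2$. The matrices $H_1,H_2,V$ are independent. By \eqref{reg}--\eqref{tails} there is a real number $a_0=O(\log L)$ such that
\begin{equation}\label{K1}
\Tr(K_1-\zeta)^{-1}=a_0+\ii+o(1)\qquad\text{for }|\zeta|\le T^3,\ \im\zeta\ge T/2 .
\end{equation}

The matrix $(K_2-\omega_*)^{-1}$ solves the Dyson equation of $H_2$ at the point
\[
z'=\omega_*-T\Tr(K_2-\omega_*)^{-1}=z+T(a_0+\ii+o(1)).
\]
The imaginary part of its trace is $O(T/L)$. Proposition \ref{global}, applied to $H_2/\sqrt T$, gives $\Tr G_2(z')=\Tr(K_2-\omega_*)^{-1}+o_\PP(T/L)$. So $\|G_2(z')\|_\hs^2\lesssim1/L$ with probability tending to $1$. On this event the spectrum of $H_2$ is at distance at least $cT^5$ from $z'$. Hence
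\[
\|G_2(E+\zeta)\|_\hs^2\lesssim1/L\quad(|\zeta|\le T^2),\qquad E_1:=E+T\Tr G_2(E)=O(T\log L).
\]
We condition on such an $H_2$.

By \eqref{K1} and Rouch\'e's theorem, the Dyson solution $M_1$ of $H_1$ satisfies $\im\Tr M_1(E_1+\zeta)\to1$, uniformly for bounded $\zeta\in\C^+$. Apply Proposition \ref{lsy} to $(K_1-E_1)/n$, with $\tau=T/n\asymp n^{-9/10}$, $g=n^{-19/20}$ and $g'=n^{-1/10}$. Its hypothesis follows from \eqref{blocks}, and $\rho\to1/\pi$. So the spectrum of $H_1-E_1$ converges to the ${\rm Sine}_\beta$ process of intensity $1/\pi$.

To return to $H$, put $\Sigma=T(VG_2(E+\zeta)V^*-\Tr G_2(E))$ and $G_1=G_1(E_1+\zeta)$. Schur's formula gives
\[
\det(H-E-\zeta)=\det(H_2-E-\zeta)\det(H_1-E_1-\zeta)\det(1-\Xi),\qquad\Xi=G_1^{1/2}\Sigma\,G_1^{1/2}.
\]
By Proposition \ref{local}(ii), $\|G_1\|_\hs=O_\PP(1)$. Moreover $\|H_1-K_1\|\lesssim\sqrt{TL}$ with probability tending to $1$. Then $H_1$ has $O(u)$ eigenvalues within distance $u$ of $E_1$, for every $u\ge\sqrt{TL}$. Hence $\Tr|G_1|=O_\PP((TL)^{1/4})$.

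In an eigenbasis of $H_1$, each entry of $\Sigma$ has $L^2$ norm $O(T/\sqrt L)$ with respect to $V$. So $\|\Xi\|_\hs$ and $\Tr\Xi$ have conditional $L^2$ norms
\[
O(TL^{-1/2}\Tr|G_1|)=O_\PP(T^{-5/4}),
\]
locally uniformly in $\zeta$. As $\Xi$ is holomorphic in $\zeta$, we get $\det(1-\Xi)\to1$ locally uniformly, in probability. Taking logarithmic derivatives,
\[
\im\Tr G(E+\zeta)-\im\Tr G_1(E_1+\zeta)\longrightarrow0\quad\text{in probability}.
\]
By Lemma \ref{poisson}, the spectrum of $H-E$ has the same limit as that of $H_1-E_1$.

\subsubsection{The eigenvectors}
We apply Lemma \ref{signs} with all indices in $\mathcal K$ and $\Gamma'=\Gamma$. By \eqref{tails}, $\max|c_k|^2\pi_k\to0$. Let $d_k$ be a fixed entry of $c_kc_k^*-\Gamma$. Since the $v_j$ are orthonormal, \eqref{que} amounts to $\sum_kd_kv_j(k)\overline{v_{j'}(k)}=o_\PP(1)$. By \eqref{window} and \eqref{tails}, the indices with $|\kappa_k|>L$ contribute $O_\PP(T/L)$.

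Partition $[-L,L]$ into intervals $I$ as in \eqref{blocks}. Put $\pi_I=\sum_{\kappa_k\in I}\pi_k$ and
\[
X_I=\frac1{\pi_I}\sum_{j,j'\in\mathcal J}\Big|\sum_{\kappa_k\in I}d_kv_j(k)\overline{v_{j'}(k)}\Big|,\qquad X_I'=\frac{|\mathcal J|}{\pi_I}\sum_{j\in\mathcal J}\sum_{\kappa_k\in I}|v_j(k)|^2 .
\]
The $\pi_k$ are comparable within a block. So \eqref{window} and \eqref{blocks} show that $X_I$ and $X_I'$ are bounded in $L^2$. As $\sum_I\pi_I\lesssim1$, it suffices to show that $X_I\to0$ in probability, uniformly in $I$.

Replace all the $\kappa_k\in I$ by one point of $I$. This shifts the mean of the Gaussian matrix $H$ by $O(\ell^{3/2})$ in Hilbert--Schmidt norm. So it changes the law of $H$ by $O(\ell^{3/2}T^{-1/2})=o(1)$ in total variation. The new law is invariant under conjugation by a Haar orthogonal or unitary matrix $O$ acting on the block. For $D={\rm diag}(d_k)_{\kappa_k\in I}$ and vectors $v,v'$ in the block, the fourth moments of the Haar measure give
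\[
\E_O|\la Ov',DOv\ra|^2\lesssim\ell^{-2}\big(|\Tr D|^2+\|D\|_\hs^2\big)\|v\|^2\|v'\|^2 .
\]
By \eqref{blocks} and \eqref{tails}, $\Tr D=o(\ell)$ and $\|D\|_\hs^2\lesssim T^{1/8}\ell=o(\ell^2)$. Thus the average of $X_I$ over $O$ is $o(1)X'_I$. The variable $X_I'$ remains tight under the new law. Hence $X_I\to0$ in probability under the new law, and therefore under the original one. This completes the proof of Theorem \ref{T3}.\qed

\subsection{The case of a nonconstant density}\label{nonconstant}
Assume \eqref{setting} with $\varphi$ nonconstant, and assume \eqref{const}. Translate so that $\omega=\omega_K(z)$ is purely imaginary. Then $\omega_K(E+\zeta)/t\to\varphi(\zeta)$.

\emph{Step 1: the test vectors live far from $\omega$.} Let $\sigma$ be a limit point, on $\R\cup\{\infty\}$, of the measures $\sum_k|c_k|^2\pi_k\delta_{\kappa_k/t}$. Since $t\|M(E+\zeta)\|_\hs^2\to1$, the trace of \eqref{const} reads
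\[
\int\frac{1+u^2}{|u-w|^2}\,d\sigma(u)=\Tr\Gamma\qquad\text{for }w\in\varphi(\C^+).
\]
The set $\varphi(\C^+)$ is open, and after multiplication by $\im w$ both sides are harmonic in $w$. So the identity holds on all of $\C^+$. Uniqueness in the Herglotz representation gives $\sigma(\R)=0$.

Hence there is $L\to\infty$ such that the indices outside $\mathcal N=\{k:|\kappa_k|>Lt\}$ carry a vanishing part of $\sum|c_k|^2\pi_k$. By \eqref{window}, we may set $c_k=0$ for $k\notin\mathcal N$.

\emph{Step 2: finitely many coordinates.} Let $I\subset\mathcal N$ have fixed size. We claim that, for the test vectors $e_k/\sqrt{\pi_k}$, $k\in I$, every limit of the local measure is a marking with identity covariance.

Let $G=G(E+\zeta)$. Let $G'$ be the corresponding resolvent of the minor obtained by deleting $I$, and let $V$ be the $I\times I^c$ block of $U$. By interlacing, $|\Tr G-\Tr G'|\lesssim1$. Proposition \ref{local}(ii) then shows that $\Tr G'-\Tr M(z)$ and $\|G'\|_\hs$ are $O_\PP(1)$. By Schur's formula,
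\[
(G_{II})^{-1}=K_{II}+\sqrt t\,U_{II}-E-\zeta-tVG'V^*=K_{II}-\omega+O_\PP(t).
\]
Since $I\subset\mathcal N$, it follows that $G_{II}=K_{II}^{-1}(1+o_\PP(1))$. Therefore
\begin{gather*}
\Tr G-\Tr G'=\Tr\big[G_{II}(1+tVG'^2V^*)\big]=o_\PP(1),\\
\im G_{II}=G_{II}(\im\zeta+tV\im G'\,V^*)G_{II}^*=tK_{II}^{-1}\big(V\im G'\,V^*+o_\PP(1)\big)K_{II}^{-1}.
\end{gather*}
Here $\pi_k\sim t/\kappa_k^2$. In an eigenbasis of the minor, $V$ has i.i.d. standard Gaussian entries, independent of the minor. The claim follows from Lemma \ref{poisson}. It holds for every sequence of sets $I$, hence uniformly in $I$.

\emph{Step 3: conclusion.} Now let $I\subset\mathcal N$ consist of the indices of the $d$ largest numbers $|c_k|^2\pi_k$ (all of $\mathcal N$ if $|\mathcal N|<d$). Let $d\to\infty$ slowly, and pass to a subsequence along which $\sum_{k\in I}\pi_kc_kc_k^*\to\Gamma''$. By Step 2, the local measure built from the vectors $\sum_{k\in I}c_kv_j(k)$ is asymptotically a $\Gamma''$-marking. On $\mathcal K=\mathcal N\setminus I$ we have $\max|c_k|^2\pi_k\lesssim1/d\to0$.

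We check \eqref{que} with $\Gamma'=\Gamma-\Gamma''$. For a real $f\in C_c(\R)$, consider the matrices
\[
Y_k=\Big(f(\lambda_j-E)f(\lambda_{j'}-E)\big(\pi_k^{-1}v_j(k)\overline{v_{j'}(k)}-\delta_{jj'}\big)\Big)_{j,j'} .
\]
With $F=f^2(H-E)$, we have
\[
\Tr Y_kY_{k'}=\frac{|F_{kk'}|^2}{\pi_k\pi_{k'}}-\frac{(F^2)_{kk}}{\pi_k}-\frac{(F^2)_{k'k'}}{\pi_{k'}}+\Tr F^2 .
\]
By \eqref{window} this is bounded in every $L^q$. For $k\ne k'$ it is a continuous function of the local measure of Step 2, and it has mean zero under a marking with identity covariance. So $\E\Tr Y_kY_{k'}\to0$, uniformly in $k\ne k'$ in $\mathcal N$. It follows that
\[
\E\Big\|\sum_{k\in\mathcal K}\pi_k(c_kc_k^*)_{ab}\,Y_k\Big\|_\hs^2\lesssim o(1)+\sum_{k\in\mathcal K}|c_k|^4\pi_k^2\longrightarrow0,
\]
which is \eqref{que}.

By Lemma \ref{signs}, the coordinates in $\mathcal K$ add independent Gaussian vectors of covariance $\Gamma-\Gamma''$ to the marks. This operation is continuous in law on local measures. This holds at multiple points too, because the joint law of the added vectors is invariant under orthogonal or unitary mixing of the indices $j$. The result is a $\Gamma$-marking, and Theorem \ref{T2} is proved.\qed

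\subsection{Proof of Corollary \ref{cor}}
We return to the notation of the Introduction. Along a subsequence, either $y\|M\|\gtrsim1$ or $y\|M\|\to0$. In the first case $\eta=o(N^{-1/4})$, and Theorem \ref{T3} applies. In the second case we verify \eqref{const}.

Let $z'=E+\eta\zeta$, $M'=M(z')$ and $D'=\im z'+\cS[\im M']$. Recall that $D=\eta+\cS[\im M]$. We have
\[
M'-M=M'\big(z'-z+\cS[M'-M]\big)M,
\]
and the middle factor has norm $O(y)$ by \eqref{pick}. Hence $M'=(1+o(1))M$. Since $D'\asymp y$, we get $\im M'=(1+o(1))M^*D'M$ as quadratic forms. Consequently
\[
D'_i=(1+o(1))\sum_k\tau_{ik}D'_k,\qquad D_i=(1+o(1))\sum_k\tau_{ik}D_k,\qquad\tau_{ik}=\sum_js_{ij}|M_{kj}|^2 .
\]
The ratios $D_i'/D_i$ are bounded above and below. Up to $o(1)$, each of them is an average of all of them, with weights proportional to $\tau_{ik}D_k$. These weights are comparable for different $i$, so averaging contracts the oscillation by a fixed factor. Thus the oscillation of the ratios is $o(1)$. Therefore $\im M'$ is a scalar multiple of $\im M$, up to a factor $1+o(1)$ in the sense of quadratic forms. This gives \eqref{const}.\qed

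\section{Appendix: consequences of the Poincar\'e inequality}
A law on $\R^d$ satisfies a Poincar\'e inequality with constant $C_0$ if ${\rm Var}f\le C_0\E|\nabla f|^2$ for all smooth $f$. This property passes to products with the same constant. It has the following two consequences \cite{Led}. For $q\ge2$,
\begin{equation}\label{Lq}
\|f-\E f\|_q\le C_q\sqrt{C_0}\,\big\||\nabla f|\big\|_q .
\end{equation}
If $f$ is $1$-Lipschitz, then $\E\exp(c|f-\E f|)\le2$ for some $c=c(C_0)>0$. In particular, if $Z>0$ and $\log Z$ is $O(1/Y)$-Lipschitz, then for $Y\ge Y_0(q,C_0)$,
\begin{equation}\label{reverse}
\|Z\|_q\le2e^{\E\log Z}\le2\E Z,\qquad\PP(Z<\tfrac12\E Z)\le2e^{-c'Y}.
\end{equation}

\begin{lemma}[see \cite{BGMZ}]\label{PI}
If $|b|\le B_*$ and $g\sim N(0,v)$ is independent of $b$, then $b+g$ satisfies a Poincar\'e inequality with constant $v(1+e^{4B_*^2/v})$.
\end{lemma}
\begin{proof}
Let $\nu_b=N(b,v)$. The density of $\nu_{b'}$ with respect to $\nu_b$ has second moment $e^{(b-b')^2/v}$. By Cauchy--Schwarz, $|\nu_{b'}(f)-\nu_b(f)|^2\le e^{4B_*^2/v}\,{\rm Var}_{\nu_b}f$. Decompose the variance of $f(b+g)$ by conditioning on $b$, and use the Gaussian Poincar\'e inequality.
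\end{proof}

\end{document}
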